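\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}

\title[Optimality of the disk for magnetic eigenvalues]{On the optimality of the disk for higher magnetic eigenvalues in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Baur on the Dirichlet Laplacian with a homogeneous magnetic field $B$. Among bounded simply-connected planar domains of unit area, the disk minimizes the $n$-th eigenvalue whenever $B\ge2\pi n$. Above this threshold we obtain a sharp stability estimate: the $n$-th eigenvalue of the shifted operator exceeds that of the disk by a factor of at least $\exp(cB\alpha^2)$, where $\alpha$ is the Fraenkel asymmetry. We also show that the threshold cannot be lowered if $n\ge2$, and that simple connectivity cannot be dropped if $n\ge3$.
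\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Erd\H{o}s~\cite{E} showed that the Faber--Krahn inequality in the plane persists in a homogeneous magnetic field. Ghanta, Junge and Morin~\cite{GJM} added a remainder to his inequality, involving the power $10/3$ of the asymmetry (the power $3$ for weak fields), and suggested that the right power is $2$. For higher eigenvalues, Baur~\cite{Ba1} found numerically that the minimizer of the $n$-th eigenvalue is a disk once the normalized flux reaches $n$, and he conjectured that this holds for all $n$.

To our knowledge, the strongest result towards this conjecture is due to Lotoreichik and Morin~\cite{LM}. Building on the strong field analysis of~\cite{BLRS,HS}, they proved that optimal domains approach a disk as the field tends to infinity. Their estimate contains a logarithmic error, so it does not identify the minimizer for any fixed field.

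The endpoint of the conjecture is a P\'olya-type bound on the number of eigenvalues below the second Landau level. This bound is known for tiling domains~\cite{FLW} and, since recently, for the disk~\cite{Ba2}. Two other recent results for simply-connected domains are related in spirit but are not used here. They are the non-magnetic P\'olya inequality of Tang and Wang~\cite{TW}, and the Dirac Faber--Krahn inequality of Ammari and Qiu~\cite{AQ}, whose proof also combines a degree with the isoperimetric inequality.

In this paper we prove Baur's conjecture in its whole range, and we give the estimate of~\cite{LM} its optimal form.

\subsection{Statement of the results}
For a bounded open set $\Omega\subset\R^2$ and $B>0$, let
$0<\lambda_1(\Omega,B)\le\lambda_2(\Omega,B)\le\cdots$
be the eigenvalues, with multiplicities, of the Dirichlet realization of
\[
\mathscr L_{\Omega,B}=-(\nabla-i\mathbf A)^2-B,\qquad \mathbf A=\tfrac B2(-x_2,x_1).
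\]
We write $\D$ for the disk of unit area. The Fraenkel asymmetry $\alpha(\Omega)$ is the infimum of $|\Omega\triangle\mathcal D|/|\Omega|$ over all disks $\mathcal D$ with $|\mathcal D|=|\Omega|$. The main result \cite[Theorem 1]{LM} states that, for bounded simply-connected $\Omega$ of unit area and $B\ge B_n$,
\begin{equation}\label{eq.LM}
\frac{\lambda_n(\Omega,B)}{\lambda_n(\D,B)}\ge1+c_nB\alpha(\Omega)^3-\frac{\ln B}{c_n}.
\end{equation}
Our first theorem is \cite[Conjecture 4.2]{Ba1}, as formulated in \cite[Conjecture 1]{LM}, together with the case of equality above the threshold.

\begin{theorem}\label{thm.1}
Let $n\in\N$, and let $\Omega\subset\R^2$ be a bounded simply-connected domain of unit area. Then
\[
\lambda_n(\Omega,B)\ge\lambda_n(\D,B)\qquad\text{for all }B\ge2\pi n .
\]
If $B>2\pi n$, equality holds only when $\Omega$ is a disk. For $0<B\le2\pi n$ one has $\lambda_n(\Omega,B)\ge2B$.
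\end{theorem}

By scaling, the last assertion gives $\#\{k:\lambda_k(\Omega,B)<2B\}<B|\Omega|/2\pi$ for every bounded simply-connected domain. This is the P\'olya-type bound mentioned above.

For the stability estimate, let $R(\Omega)$ be the maximal conformal radius, that is, the largest value of $|f'(0)|$ over conformal maps $f$ from the disk of radius one onto $\Omega$. Set
\[
\eta(\Omega)=1-\frac{\pi R(\Omega)^2}{|\Omega|}.
\]
This quantity vanishes only for disks, and $\eta(\Omega)\ge c_*\alpha(\Omega)^2$ with a universal constant $c_*>0$; see Section~\ref{sec.conf}.

\begin{theorem}\label{thm.2}
For all $n\in\N$ and $B_0>2\pi n$ there exists $c>0$ such that, for every bounded simply-connected domain $\Omega$ of unit area and all $B\ge B_0$,
\[
\frac{\lambda_n(\Omega,B)}{\lambda_n(\D,B)}\ge e^{cB\eta(\Omega)}\ge e^{cc_*B\alpha(\Omega)^2}.
\]
If $B_0$ is large enough, depending on $n$, one can take $c=1/(14\pi)$.
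\end{theorem}

Compared with \eqref{eq.LM}, the logarithm has disappeared, the growth in $B$ is exponential, and the power of $\alpha$ is $2$. This power and this type of growth are optimal (Remark~\ref{rem.sharp}). For $n=1$ we obtain the power expected in~\cite{GJM}, for simply-connected domains and $B>2\pi$. Finally, the hypotheses are sharp in the following sense.

\begin{theorem}\label{thm.3}
{\rm(i)} Let $n\ge2$. For every $B<2\pi n$ close enough to $2\pi n$, some bounded simply-connected domain $\Omega$ of unit area satisfies $\lambda_n(\Omega,B)<\lambda_n(\D,B)$. Moreover, Theorem~\ref{thm.2} is false for $B_0=2\pi n$.

{\rm(ii)} Let $n\ge3$. For every $B\ge2\pi n$, some annulus $\Omega$ of unit area satisfies $\lambda_n(\Omega,B)<\lambda_n(\D,B)$.
\end{theorem}

We do not know whether simple connectivity is needed for $n=2$. The rectangle and Dirac problems of~\cite{LM} are not treated here.

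The proofs have three steps.
\begin{itemize}
\item The operator factorizes as a multiple of $a^*a$, and we pass to the form of $aa^*$. From $n$ trial functions we build a single function which has modulus one and winding number at least $n$ on the boundary (Lemma~\ref{lem.trial}). The topological input is the Blaschke product argument of Fisher and Micchelli~\cite{FM}.
\item We bound the energy of this function from below on its level sets (Lemma~\ref{lem.level}). The use of Stokes' theorem and of the isoperimetric inequality at this point follows Erd\H{o}s~\cite{E}. The index $n$ enters through the winding number, and a Riccati equation makes the bound sharp.
\item For stability we treat the Riemann map as a perturbation of a linear map in the Dirichlet norm, which requires no regularity of the boundary.
\end{itemize}
Section~\ref{sec.disk} collects facts about the disk. The inequalities of Theorem~\ref{thm.1} are proved in Section~\ref{sec.main}. Theorem~\ref{thm.2}, which contains the equality case, is proved in Section~\ref{sec.stab}, and Theorem~\ref{thm.3} in Section~\ref{sec.counter}. The appendix contains a proof of the lemma on Blaschke products.

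\section{On the eigenvalues of the disk}\label{sec.disk}

We identify $\R^2$ with $\C$ and rescale to $B=2$. Then $\mathscr L_{\Omega,2}=4a^*a$, where
\[
a=\partial_{\bar z}+\frac z2,\qquad a^*=-\partial_z+\frac{\bar z}2,\qquad aa^*-a^*a=1 .
\]
Let $\nu_n(\Omega)$ be the $n$-th min-max value of $\|au\|^2/\|u\|^2$ on $H^1_0(\Omega)$, so that
$\lambda_n(\Omega,B)=2B\,\nu_n(\sqrt{B/2}\,\Omega)$.
From now on we work with the rescaled domain. We write $\Phi=|\Omega|/\pi$ for its flux, which equals $B/2\pi$ in the setting of the theorems, and $D_\Phi=\{|z|^2<\Phi\}$.

If $u=z^{n-1}e^{-x/2}M(x)$ with $x=|z|^2$, then $au=z^ne^{-x/2}M'(x)$. Hence the lowest eigenvalue on $D_\Phi$ with angular momentum $n-1$ is
\[
\mu_n(\Phi)=\min_{M(\Phi)=0}\frac{\int_0^\Phi x^ne^{-x}|M'|^2\dd x}{\int_0^\Phi x^{n-1}e^{-x}|M|^2\dd x}.
\]
Write $\mu=\mu_n(\Phi)$. The minimizer with $M(0)=1$ is Kummer's function $M={}_1F_1(-\mu;n;x)$. It is positive on $[0,\Phi)$ and solves $xM''+(n-x)M'+\mu M=0$. Thus $K=-M'$ satisfies
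\begin{equation}\label{eq.K}
K=\frac\mu n\,{}_1F_1(1-\mu;n+1;x)=\mu x^{-n}e^xI(x)>0,\qquad I(x)=\int_0^xy^{n-1}e^{-y}M(y)\dd y .
\end{equation}
The function $\mu_n$ is real-analytic, and the usual formula for moving a Dirichlet endpoint gives
\begin{equation}\label{eq.had}
-\frac{\mu_n'(\Phi)}{\mu_n(\Phi)}=\frac{\Phi^ne^{-\Phi}K(\Phi)^2}{\int_0^\Phi x^ne^{-x}K^2\dd x}>0 .
\end{equation}
The solution $M=1-x/n$ shows that $\mu_n(n)=1$. Therefore $\mu_n(\Phi)<1$ exactly when $\Phi>n$.

\begin{lemma}\label{lem.disk}
{\rm(i)} We have $\mu_k(\Phi)<\mu_n(\Phi)$ for $k<n$. In particular $\nu_n(D_\Phi)\le\mu_n(\Phi)$.

{\rm(ii)} Let $\Phi\ge n$, $p_0=\mu M/K$ and $q_0=p_0+x-n$. Then, on $[0,\Phi]$,
\[
p_0'+\frac{p_0q_0}x=-\mu,\qquad p_0\ge\mu(\Phi-x),\qquad q_0=\frac{xK'}K\ge0 .
\]
If $\Phi>n$, then $K'>0$ on $[0,\Phi]$.

{\rm(iii)} For $\Phi\ge n$ we have $M\ge\frac12$ on $[0,\frac13]$ and, with constants depending only on $n$,
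\[
K(x)\asymp\mu e^x(1+x)^{-n},\qquad \mu_n(\Phi)\asymp\Phi^ne^{-\Phi}.
\]
Moreover $-\mu_n'/\mu_n\ge\frac12$ for large $\Phi$.
\end{lemma}

\begin{proof}
(i) We have $-(x^ke^{-x}M')'=x^{k-1}e^{-x}(\mu M-(n-k)K)$. Multiplying by $M$ and integrating shows that the $k$-th quotient of $M$ is less than $\mu$.

(ii) Kummer's equation reads $xK'=\mu M-(n-x)K$, that is, $q_0=xK'/K$. Since $\mu\le1$, the Taylor coefficients of $K$ are non-negative, and they are positive if $\mu<1$. Finally $p_0'=-\mu-p_0K'/K\le-\mu$ and $p_0(\Phi)=0$.

(iii) Since $M\le1$, we have $I\le\min\{x^n/n,(n-1)!\}$ and $K\le e^x$. So $M\ge\frac12$ on $[0,\frac13]$, and $I\asymp x^n(1+x)^{-n}$. This gives the estimate on $K$, and $\int_0^\Phi K=1$ gives the one on $\mu$. The right side of \eqref{eq.had} equals $I(\Phi)^2\Phi^{-n}e^\Phi/\int_0^\Phi I^2x^{-n}e^x\dd x$. As $I$ is increasing, its lower limit as $\Phi\to\infty$ is at least $1$.
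\end{proof}

\section{Eigenvalues of simply-connected domains}\label{sec.main}

It suffices to prove lower bounds for smooth Jordan domains. Indeed, let $f\colon D_1\to\Omega$ be conformal, and let $\Omega^r$ be $f(rD_1)$ dilated to have area $|\Omega|$. Then $\Omega^r$ is smooth for $r<1$. The dilation factor tends to $1$, and $f(rD_1)$ exhausts $\Omega$. Hence, as $r\to1$,
\begin{equation}\label{eq.approx}
\limsup\nu_n(\Omega^r)\le\nu_n(\Omega),\qquad\alpha(\Omega^r)\to\alpha(\Omega),\qquad\limsup R(\Omega^r)\le R(\Omega).
\end{equation}

The following lemma is essentially contained in~\cite{FM}; a proof is given in the appendix. Unimodular constants count as Blaschke products of degree zero.

\begin{lemma}\label{lem.blaschke}
Let $Y\subset\C^N$ be a subspace of dimension $n\ge1$. There is a Blaschke product $b=\sum_jb_j\zeta^j$ of degree at most $N-n$ such that $(b_0,\dots,b_{N-1})\in Y$.
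\end{lemma}

For a smooth Jordan domain $\Omega$, we call $v\in C^\infty(\overline\Omega)$ \emph{admissible} if $|v|=1$ on $\partial\Omega$ and the winding number of $v$ along $\partial\Omega$ is at least $n$.

\begin{lemma}\label{lem.trial}
Let $\Omega$ be a smooth Jordan domain with $\nu_n(\Omega)<\lambda\le1$. Then there is an admissible $v$ with $\|a^*v\|^2<\lambda\|v\|^2$.
\end{lemma}

\begin{proof}
Choose $\lambda'<\lambda$ and an $n$-dimensional space $\mathcal U\subset C_c^\infty(\Omega)$ on which $\|au\|^2\le\lambda'\|u\|^2$. If $v\in C^\infty(\overline\Omega)$, $u\in\mathcal U\setminus\{0\}$ and $\|a^*v-u\|\le\eps\|u\|$ with $0\le\eps<1$, then
\[
(1-\eps)\|u\|^2\le|\langle a^*v,u\rangle|=|\langle v,au\rangle|\le\sqrt{\lambda'}\,\|v\|\|u\| .
\]
Consequently
\begin{equation}\label{eq.dual}
0<\|a^*v\|\le\frac{1+\eps}{1-\eps}\sqrt{\lambda'}\,\|v\| .
\end{equation}
It remains to find such a pair with $v$ admissible and $\eps$ small.

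Let $\zeta\colon\overline\Omega\to\overline{D_1}$ be a Riemann map; it is smooth up to the boundary. Let $H$ be holomorphic in $\Omega$ and smooth on $\overline\Omega$, with $\operatorname{Re}H=|z|^2/2$ on $\partial\Omega$. Put $E=e^{|z|^2/2-\overline H}$. On $\partial\Omega$ this function has modulus one and winding number zero. Moreover $a^*(Eg)=-E\partial_zg$ for any $g$.

For $u\in\mathcal U$ let $g_u=-(\pi\bar z)^{-1}*(u/E)$, so that $a^*(Eg_u)=u$. On $\partial\Omega$ expand $g_u=\sum_{k\in\mathbb Z}c_k(u)\zeta^k$. The $c_k$ are linear in $u$ and decay rapidly in $k$.

The map $u\mapsto(c_k(u))_{k\ge1}$ is injective. Otherwise, for some $u\ne0$, there is a holomorphic $h$ such that $v=E(g_u+\bar h)$ vanishes on $\partial\Omega$. Then $a^*v=u$ and $\|a^*v\|^2=\|av\|^2+\|v\|^2$, which contradicts \eqref{eq.dual} with $\eps=0$, because $\lambda'<1$.

So for large $N$ the vectors $(\overline{c_N(u)},\dots,\overline{c_1(u)})$ form an $n$-dimensional subspace of $\C^N$. Lemma~\ref{lem.blaschke} provides $u\in\mathcal U$ and a Blaschke product $b$ of degree at most $N-n$ with $c_k(u)=\overline{b_{N-k}}$ for $1\le k\le N$. Here $u\ne0$, since $b$ cannot vanish to order $N$ at the origin. On $\partial\Omega$, the functions $\zeta^N\overline{b(\zeta)}$ and $g_u-\sum_{k>N}c_k(u)\zeta^k$ have the same Fourier coefficients of positive index. Their difference is therefore the trace of $\bar h$, with $h$ holomorphic and smooth on $\overline\Omega$. The function
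\[
v=E\Big(g_u-\sum_{k>N}c_k(u)\zeta^k+\bar h\Big)
\]
equals $E\zeta^N\overline{b(\zeta)}$ on $\partial\Omega$. It is thus admissible, with winding number $N-\deg b\ge n$. Finally, $a^*v-u=E\,\partial_z\sum_{k>N}c_k(u)\zeta^k$ has norm at most $\eps_N\|u\|$, where $\eps_N\to0$ uniformly on $\mathcal U$. We conclude by \eqref{eq.dual}, taking $N$ large.
\end{proof}

Let $v$ be admissible and $w=|v|$. Since the winding number is positive, $w$ vanishes somewhere. For $0<t<1$ the set $U_t=\{w<t\}$ is relatively compact in $\Omega$, and $X(t)=|U_t|/\pi$ is strictly increasing. The regular values of $w$ in $(0,1)$ form an open set $\mathcal T$ of full measure. For $t\in\mathcal T$ let $\ell(t)$ be the length of $\{w=t\}$, and note that
\[
\pi X'(t)=\int_{\{w=t\}}\frac1{|\nabla w|}>0 .\qquad\text{We also put}\quad S(t)=\int_{\{w=t\}}|\nabla w| .
\]
Let $W\colon[0,\Phi]\to[0,1]$ be the non-decreasing rearrangement of $\min\{w,1\}$ with respect to area divided by $\pi$. It is continuous, with $W(X(t))=t$, $W(0)=0$ and $W(\Phi)=1$. On $\mathcal R=X(\mathcal T)$ we have $\int_{\mathcal R}W'=1$. Hence $W$ is absolutely continuous, and $W'=0$ almost everywhere outside $\mathcal R$. Define
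\[
\gamma(x)=\frac{4\pi x}{S(t)X'(t)}\quad\text{for }x=X(t)\in\mathcal R,\qquad\gamma=0\quad\text{outside }\mathcal R .
\]
By the isoperimetric and Cauchy--Schwarz inequalities,
\begin{equation}\label{eq.iso}
4\pi^2x\le\ell(t)^2\le\pi X'(t)S(t)=\frac{4\pi^2x}{\gamma(x)},\qquad x=X(t)\in\mathcal R .
\end{equation}
In particular $0\le\gamma\le1$. We also have
\begin{equation}\label{eq.norm}
\|v\|^2=\pi\int_0^\Phi W^2\dd x+\int_\Omega(w^2-1)_+ .
\end{equation}

\begin{lemma}\label{lem.level}
Let $v$ be admissible and $\mu>0$. Let $p$ be Lipschitz on $[0,\Phi]$, and put $q=p+x-n$. Assume that $p,q\ge0$ and that $p'+\gamma pq/x\le-\mu$ almost everywhere. Then
\[
\|a^*v\|^2\ge\pi\mu\int_0^\Phi W^2\dd x+\int_\Omega(w^2-1)_++\pi p(\Phi).
\]
\end{lemma}

\begin{proof}
Where $v\ne0$, write locally $v=we^{i\theta}$ and put $\mathbf j=\nabla\theta-\mathbf A$. On a regular level set let $(\mathbf n,\mathbf t)$ be the positively oriented orthonormal frame with $\mathbf n=\nabla w/|\nabla w|$. With $\nabla^{\mathbf A}=\nabla-i\mathbf A$,
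\[
2|a^*v|=|(\nabla^{\mathbf A}_{\mathbf n}-i\nabla^{\mathbf A}_{\mathbf t})v|=\big||\nabla w|+w\,\mathbf j\cdot\mathbf t+iw\,\mathbf j\cdot\mathbf n\big|\ge|\nabla w|+w\,\mathbf j\cdot\mathbf t .
\]
For $\sigma\ge0$ we have $|a^*v|^2\ge2\sigma|\nabla w||a^*v|-\sigma^2|\nabla w|^2$. Hence
\begin{equation}\label{eq.point}
\frac{|a^*v|^2}{|\nabla w|}\ge\sigma(1-\sigma)|\nabla w|+\sigma w\,\mathbf j\cdot\mathbf t .
\end{equation}

Let $t>1$ be a regular value. Then $\mathbf n$ is the inner normal of $\{w>t\}$, and $v$ has no zero in this set. Stokes' theorem gives $\int_{\{w=t\}}\mathbf j\cdot\mathbf t=2|\{w>t\}|$. By \eqref{eq.point} with $\sigma=1$ and the coarea formula,
\[
\int_{\{w>1\}}|a^*v|^2\ge\int_1^\infty2t\,|\{w>t\}|\dd t=\int_\Omega(w^2-1)_+ .
\]

Now let $t\in\mathcal T$. Then $\mathbf n$ is the outer normal of $U_t$, and $v$ has no zero in $\overline\Omega\setminus U_t$. So the total winding number of $v$ along $\partial U_t$ equals its winding number along $\partial\Omega$, and
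\[
\int_{\{w=t\}}\mathbf j\cdot\mathbf t\ge2\pi n-2|U_t|=2\pi(n-X(t)).
\]
We use \eqref{eq.point} with $\sigma=p/(p+q)\in[0,1]$, evaluated at $x=X(t)$. (The denominator can vanish only at $x=n$.) Since $n-x=p-q$, the coarea formula and the substitution $t=W(x)$ give
\[
\frac1\pi\int_{\{w<1\}}|a^*v|^2\ge\int_{\mathcal R}\Big(\frac{4pq}{(p+q)^2}\frac{xW'^2}\gamma+\frac{2p(p-q)}{p+q}WW'\Big)\dd x .
\]
By the arithmetic-geometric mean inequality, the first term is at least $\frac{4pq}{p+q}WW'-\gamma\frac{pq}xW^2$. The integrand is therefore at least $2pWW'-\gamma\frac{pq}xW^2$, and this expression vanishes almost everywhere outside $\mathcal R$. Integrating by parts,
\[
\frac1\pi\int_{\{w<1\}}|a^*v|^2\ge p(\Phi)-\int_0^\Phi\Big(p'+\gamma\frac{pq}x\Big)W^2\dd x\ge p(\Phi)+\mu\int_0^\Phi W^2\dd x .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm.1}]
We claim that, for every bounded simply-connected domain,
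\begin{equation}\label{eq.main}
\nu_n(\Omega)\ge\mu:=\min\{1,\mu_n(\Phi)\}.
\end{equation}
By \eqref{eq.approx} we may assume that $\Omega$ is smooth. If \eqref{eq.main} fails, Lemma~\ref{lem.trial} gives an admissible $v$ with $\|a^*v\|^2<\mu\|v\|^2$. Apply Lemma~\ref{lem.level} with $p=n-x$ if $\Phi<n$, and with $p=p_0$ if $\Phi\ge n$. The second choice is allowed by Lemma~\ref{lem.disk}(ii), because $\gamma\le1$. Together with \eqref{eq.norm} and $\mu\le1$, this gives $\|a^*v\|^2\ge\mu\|v\|^2$, a contradiction.

For $\Phi\le n$, \eqref{eq.main} says that $\nu_n(\Omega)\ge1$. For $\Phi\ge n$, it gives $\nu_n(\Omega)\ge\mu_n(\Phi)\ge\nu_n(D_\Phi)$, by Lemma~\ref{lem.disk}(i).
\end{proof}

Taking $\Omega=D_\Phi$ shows that $\nu_n(D_\Phi)=\mu_n(\Phi)$ for $\Phi\ge n$. For $\Phi>n$ this eigenvalue is simple, since $\nu_{n-1}(D_\Phi)\le\mu_{n-1}(\Phi)<\mu_n(\Phi)<\min\{1,\mu_{n+1}(\Phi)\}\le\nu_{n+1}(D_\Phi)$.

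\section{On the stability of the disk}\label{sec.stab}

\subsection{Conformal coordinates}\label{sec.conf}
In this section $\zeta\in D_1$, $r=|\zeta|$ and $\db=\partial_{\bar\zeta}$. For a holomorphic function $f=\sum f_k\zeta^k$ put $\|f\|_{\mathscr D}^2=\sum k|f_k|^2$. When this is finite, let $\phi_f=P[|f|^2]-|f|^2$, where $P$ is the Poisson integral. If $\tilde f$ is $f$ composed with an automorphism of $D_1$ sending $0$ to $\zeta$, then
\begin{equation}\label{eq.var}
\phi_f(\zeta)=\sum_{k\ge1}|\tilde f_k|^2,\qquad\|\tilde f\|_{\mathscr D}=\|f\|_{\mathscr D}.
\end{equation}
From this and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.bounds}
0\le\phi_f\le\|f\|_{\mathscr D}^2,\qquad(1-r^2)|f'|\le\|f\|_{\mathscr D}.
\end{equation}
We recall Hardy's inequality: $\int|h|^2(1-r^2)^{-2}\le C\int|\nabla h|^2=4C\int|\db h|^2$ for $h\in H^1_0(D_1)$. It shows that the forms
\[
\fa_f(h)=\int_{D_1}e^{\phi_f}|\db h|^2,\qquad\fb_f(h)=\int_{D_1}e^{\phi_f}|f'|^2|h|^2
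\]
are bounded on $H^1_0(D_1)$, and that $\fa_f$ is coercive. Let $\nu_n[f]$ be the $n$-th min-max value of $\fa_f/\fb_f$.

If $f$ maps $D_1$ conformally onto $\Omega$, then $\|f\|_{\mathscr D}^2=\Phi$ and $\nu_n[f]=\nu_n(\Omega)$. To see the latter, substitute $u\circ f=e^{H-|f|^2/2}h$, where $H$ is holomorphic and $2\operatorname{Re}H=P[|f|^2]$. This is the torsion function gauge of~\cite{BLRS,LM}, written in conformal coordinates.

Choose $f$ with $|f'(0)|=R=R(\Omega)$. Then $(1-r^2)|f'|$ is maximal at $0$, so $f''(0)=0$. After a rigid motion,
\begin{equation}\label{eq.f}
f=R\zeta+g,\qquad g=\sum_{k\ge3}g_k\zeta^k,\qquad\kappa:=\|g\|_{\mathscr D}^2=\Phi-R^2=\Phi\,\eta(\Omega).
\end{equation}
In particular $\eta(\Omega)=0$ only for disks.

Let $T(\Omega)=\max_{\psi\in H^1_0(\Omega)}\int(2\psi-|\nabla\psi|^2)$ be the torsional rigidity. The choice $\psi\circ f=R^2(1-r^2)/4$ gives the classical bound $T(\Omega)\ge\pi R^4/8=(1-\eta)^2T(D_\Phi)$ of~\cite{PS}. The quantitative Saint-Venant inequality of~\cite{BDV} states that $T(D_\Phi)-T(\Omega)\ge c|\Omega|^2\alpha(\Omega)^2$, with a universal $c>0$. Together they give $\eta(\Omega)\ge c_*\alpha(\Omega)^2$.

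\subsection{Bounded flux}
In this subsection $J\subset(n,\infty)$ is a compact interval, and constants depend on $n$ and $J$. We first prove an estimate with a non-optimal power, and then show that it improves itself.

\begin{lemma}\label{lem.rough}
Let $\Omega$ be a bounded simply-connected domain with $\Phi\in J$ and $\nu_n(\Omega)<\mu_n(\Phi)+\eps$, where $\eps>0$ is small enough. Then $\alpha(\Omega)\le C\eps^{1/3}$ and $\kappa\le C\eps^{1/6}$.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is smooth and that $\mu+\eps\le1$, where $\mu=\mu_n(\Phi)$. Take $v$ from Lemma~\ref{lem.trial} with $\lambda=\mu+\eps$, and put $\delta=1-\gamma$. Define
\[
\xi(x)=x^{-L}\int_0^xy^{L-1}p_0q_0\,\delta\dd y .
\]
We have $0\le\xi\le\max(p_0q_0)/L$, so we can fix $L$ with $p_0+q_0+\xi\le L$. Since $p_0q_0=O(x)$, the function $\xi$ is Lipschitz. With $p=p_0+\xi$ and $q=q_0+\xi$,
\[
p'+\gamma\frac{pq}x=-\mu-\frac\xi x\big(L-\gamma(p_0+q_0+\xi)\big)\le-\mu .
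\]
Lemma~\ref{lem.level} and \eqref{eq.norm} now give $\xi(\Phi)\le\eps\Phi$. By Lemma~\ref{lem.disk}(ii) it follows that $\int_{\Phi/2}^\Phi(\Phi-x)\delta\dd x\le C\eps$. Using $\delta\le1$ on $(\Phi-\sqrt\eps,\Phi)$ and Cauchy--Schwarz elsewhere,
\begin{equation}\label{eq.eps1}
\int_{\Phi/2}^\Phi\sqrt\delta\dd x\le\sqrt\eps+C\sqrt{\eps|\ln\eps|}\le C\eps^{1/3}=:\eps_1 .
\end{equation}

Bonnesen's inequality~\cite{O} states that a Jordan domain of area $A$, perimeter $\ell$ and inradius $\rho$ satisfies $\rho\ell\ge A+\pi\rho^2$. Let $y\in\mathcal R$. Apply it to the interiors of the curves forming $\{w=W(y)\}$. These interiors lie in $\Omega$ and cover $U_{W(y)}$. If $\rho$ is the largest of their inradii, summation gives $\rho\,\ell(W(y))\ge\pi y+\pi\rho^2$. By \eqref{eq.iso}, $\rho^2-2\rho\sqrt{y/\gamma(y)}+y\le0$. So one of the curves encloses a disk of radius
\begin{equation}\label{eq.bon}
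\rho\ge\sqrt y\,\big(1-\sqrt{\delta(y)}\big).
\end{equation}
By \eqref{eq.eps1}, some $y\in(\Phi-\sqrt{\eps_1},\Phi)$ has $\delta(y)\le\eps_1<1$, and then $y\in\mathcal R$. Hence $R\ge\rho\ge\sqrt\Phi-C\sqrt{\eps_1}$, which is the bound on $\kappa$.

Next choose $y\in(\Phi/2,\Phi)$ with $\sqrt{\delta(y)}\le2\eps_1/\Phi$. Take the centre of the disk in \eqref{eq.bon} as the origin; its radius satisfies $\rho\ge\sqrt y-C\eps_1$. Put $\beta(t)=2\pi\sqrt{X(t)}/S(t)$ for $t\in\mathcal T\cap(W(y),1)$, and $\beta=0$ otherwise. Then
\[
\int_0^1\beta\dd t=\int_y^\Phi\frac{\gamma}{2\sqrt x}\dd x\ge\sqrt\Phi-\sqrt y-C\eps_1 .
\]
For $t\in\mathcal T\cap(W(y),1)$, \eqref{eq.iso} gives
\[
\int_{\{w=t\}}\frac{(\beta|\nabla w|-1)^2}{|\nabla w|}=\beta^2S-2\beta\ell+\pi X'\le\pi X'(t)\,\delta(X(t)).
\]
By Cauchy--Schwarz and the coarea formula, $Z=(\beta(w)|\nabla w|-1)_+$ satisfies $\int_\Omega Z\le\pi\eps_1$.

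Let $d(\vartheta)$ be the distance at which the ray of direction $\vartheta$ first meets $\partial\Omega$. Between the distances $\rho$ and $d(\vartheta)$ on this ray, $w$ takes every value in $(W(y),1)$. Therefore
\[
\int_0^1\beta\dd t\le d(\vartheta)-\rho+\int_\rho^{d(\vartheta)}Z(te^{i\vartheta})\dd t .
\]
Integrating in $\vartheta$, we find $\int_0^{2\pi}(\sqrt\Phi-d(\vartheta))_+\dd\vartheta\le C\eps_1$. Thus $|D_\Phi\setminus\Omega|\le C\eps_1$, and $\alpha(\Omega)\le C\eps_1$.
\end{proof}

\begin{lemma}\label{lem.bounded}
Every bounded simply-connected domain with $\Phi\in J$ satisfies $\nu_n(\Omega)\ge\mu_n(\Phi)+c\kappa$.
\end{lemma}

\begin{proof}
For $R^2>n$ and $g=\sum_{k\ge3}g_k\zeta^k$, put
\[
F(R,g)=\nu_n[R\zeta+g]-\mu_n(R^2+\|g\|_{\mathscr D}^2).
\]
By \eqref{eq.bounds}, $f\mapsto\phi_f$ and $f\mapsto(1-r^2)^2|f'|^2$ are bounded quadratic maps into $L^\infty(D_1)$. So $\fa_f$ and $\fb_f$ depend real-analytically on $f$, as bounded forms on $H^1_0(D_1)$. Since $\nu_n[R\zeta]=\mu_n(R^2)$ is a simple eigenvalue, $F$ is real-analytic near $(R,0)$ with respect to the norm $\|\cdot\|_{\mathscr D}$, and $F(R,0)=0$.

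Rotations show that $F$ is invariant under $g_k\mapsto e^{i(k-1)\vartheta}g_k$. Hence there is no linear term in $g$, and the quadratic term is diagonal:
\[
F(R,g)=\sum_{k\ge3}Q_k\,k|g_k|^2+O(\|g\|_{\mathscr D}^3),\qquad Q_k=Q_k(R).
\]
We claim that $\inf_kQ_k>0$. Consider $f_{k,t}=R\zeta+t\zeta^k/\sqrt k$.

Fix $k$. For small $t$, the map $f_{k,t}$ is conformal onto a domain whose boundary has polar radius $R+tk^{-1/2}\cos((k-1)\vartheta)+O(t^2)$. To first order a translation changes only the first harmonic, and $k-1\ge2$. So the asymmetry of this domain is at least $c_k|t|$, and Lemma~\ref{lem.rough} gives $F\ge c_k'|t|^3$. On the other hand $F$ is even in $t$, by the rotation invariance, so $F=Q_kt^2+O(t^4)$. This forces $Q_k>0$.

Now fix a small $t$ and let $k\to\infty$. For $f=f_{k,t}$,
\[
\phi_f-\phi_{R\zeta}=\frac{2Rt}{\sqrt k}(1-r^2)\operatorname{Re}\zeta^{k-1}+\frac{t^2}k(1-r^{2k}).
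\]
This function and $(1-r^2)^2(|f'|^2-R^2)$ are $O(1/k)$ uniformly on $D_1$. Hence $F\to\mu_n(R^2)-\mu_n(R^2+t^2)$. Since $|F-Q_kt^2|\le C|t|^3$ uniformly in $k$, letting $t\to0$ gives $\liminf Q_k\ge-\mu_n'(R^2)>0$. The claim follows.

By continuity of the Hessian in $g$ and compactness of $J$, we get $F(R,g)\ge c\|g\|_{\mathscr D}^2$ whenever $R^2+\|g\|_{\mathscr D}^2\in J$ and $\|g\|_{\mathscr D}$ is small. By Lemma~\ref{lem.rough}, this applies to \eqref{eq.f} if $\nu_n(\Omega)-\mu_n(\Phi)$ is below some fixed $\eps_0>0$. Otherwise the assertion follows from $\kappa\le\max J$.
\end{proof}

\subsection{Large flux}
In this subsection constants depend only on $n$.

\begin{lemma}\label{lem.large}
There is $\Phi_n$ such that every bounded simply-connected domain with $\Phi\ge\Phi_n$ satisfies $\nu_n(\Omega)\ge e^{\kappa/7}\mu_n(\Phi)$.
\end{lemma}

\begin{proof}
\emph{Step 1: large $\kappa$.} Here the argument of~\cite{HS,LM} suffices. By \eqref{eq.var},
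\[
\phi_f\le\tfrac12\big(|\tilde f_1|^2+\|f\|^2_{\mathscr D}\big)\le\tfrac12(R^2+\Phi)=\Phi-\kappa/2 .
\]
With \eqref{eq.bounds} and Hardy's inequality, $\nu_1(\Omega)\ge c\Phi^{-1}e^{-\Phi+\kappa/2}$. By Lemma~\ref{lem.disk}(iii), $\nu_n(\Omega)/\mu_n(\Phi)\ge c\Phi^{-n-1}e^{\kappa/2}$. This proves the lemma when $\kappa\ge4(n+2)\ln\Phi$. From now on we assume that $\kappa\le4(n+2)\ln\Phi$.

\emph{Step 2: the weights.} Put $\Lambda=R^2$, $x=\Lambda r^2$, $s=\Lambda-x$ and $\tau=(\kappa\ln\Lambda/\Lambda)^{1/2}$. Then $\tau\to0$ as $\Phi\to\infty$. We have
\[
\phi_f=s+\psi+\phi_g,\qquad\psi=2s\operatorname{Re}\frac g{R\zeta}.
\]
By Cauchy--Schwarz, $|g/\zeta|\le r^2(\kappa\ln(e\Lambda/s))^{1/2}$. Let $\chi=\phi_g-\phi_g(0)$. Then $|\chi|\le C\kappa r$, by \eqref{eq.bounds} for $r\ge\frac12$ and by interior gradient estimates for $r\le\frac12$. It follows that
\begin{equation}\label{eq.small}
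|\psi|\le C\tau(1+s),\qquad|\psi|+|\chi|\le C\tau(1+x),\qquad|g'/R|\le\tau(1-r^2)^{-1}.
\end{equation}
Define
\[
\omega=e^{s+\psi},\quad\omega_0=e^s,\qquad m=e^{s+\psi+\chi}|f'|^2,\quad m_0=\Lambda e^s,\quad m_1=\frac{m_0\,e^{x/4}}{(1-r^2)^2},
\]
and $\fa(h)=\int\omega|\db h|^2$, $\fb(h)=\int m|h|^2$. Then $\fa_f\ge\fa$ and $\fb_f=e^{\phi_g(0)}\fb$. For large $\Phi$, \eqref{eq.small} gives
\begin{equation}\label{eq.w1}
\omega\ge ce^{3s/4},\qquad|\omega-\omega_0|\le C\tau e^{5s/4},\qquad|m-m_0|\le C\tau m_1 .
\end{equation}
Denote by $\langle\cdot\rangle$ the mean over a circle $r=\mathrm{const}$. We have $\langle\psi\rangle=\langle g'\rangle=0$, and $\langle\chi\rangle\le0$ because $\chi$ is superharmonic. Jensen's inequality and a second order expansion of $e^{\psi+\chi}|1+g'/R|^2$ give
\begin{equation}\label{eq.w2}
\langle\omega\rangle\ge\omega_0,\qquad\langle m\rangle\le m_0+C\tau^2m_1 .
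\end{equation}

Let $\mu=\mu_n(\Lambda)$, and let $h_0$ be the multiple of $\zeta^{n-1}M(x)$ with $\int\omega_0|\db h_0|^2=\mu\int m_0|h_0|^2=1$. Here $M$ is the minimizer for the flux $\Lambda$, so $h_0$ is an eigenfunction for the weights $\omega_0,m_0$. By Lemma~\ref{lem.disk}(iii), $|\db h_0|^2$ is comparable to a multiple of $x^n(1+x)^{-2n}e^{-2s}$. Also $K\le C$, so that $M\le C(1+x)(1-r^2)$, while $M\ge\frac12$ on $[0,\frac13]$. Therefore
\begin{equation}\label{eq.h0}
\int e^{7s/4}|\db h_0|^2+\mu\int m_1|h_0|^2\le C .
\end{equation}

\emph{Step 3: a spectral gap.} Put $\|h\|_*^2=\int e^{3s/4}|\db h|^2$. We claim that, on a subspace $Y\subset H^1_0(D_1)$ of codimension at most $n$,
\begin{equation}\label{eq.gap}
\mu\int m_1|h|^2\le\frac C\Lambda\|h\|_*^2 .
\end{equation}
Note that $\mu m_1\le C\Lambda^{n+1}e^{-3x/4}(1-r^2)^{-2}$. By Hardy's inequality, the region $r>\frac12$ contributes at most $Ce^{-c\Lambda}\|h\|_*^2$.

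For $r\le\frac12$ write $h=h_1+h_2$, where $h_1$ and $h_2$ are the Cauchy transforms of the restrictions of $\db h$ to $\{r<\frac34\}$ and $\{r>\frac34\}$. Then $\|h_1\|^2_{L^2(D_1)}\le Ce^{-\Lambda/4}\|h\|_*^2$, so the contribution of $h_1$ is exponentially small as well. The function $h_2$ is holomorphic for $r<\frac34$. For $r\le\frac23$ it satisfies
\[
|h_2|\le C\int|\db h|\le C\Lambda^{-1/2}\|h\|_* .
\]
Let $Y$ consist of those $h$ for which $h_2$ vanishes to order $n$ at $0$. Then $|h_2|\le Cr^n\Lambda^{-1/2}\|h\|_*$ by the Schwarz lemma. Since $\int e^{-3x/4}r^{2n}\le C\Lambda^{-n-1}$, we obtain \eqref{eq.gap}.

\emph{Step 4: conclusion.} For large $\Phi$ the function $h_0$ violates \eqref{eq.gap}, so $\C h_0+Y$ has codimension at most $n-1$. Let $\fq=\fa-\mu\fb$ and $h\in Y$. We have
\[
\fq(h_0)\ge-C\tau^2,\qquad|\fq(h_0,h)|\le C\tau\|h\|_*,\qquad\fq(h)\ge c\|h\|_*^2 .
\]
The first bound follows from \eqref{eq.w2} and \eqref{eq.h0}, since $|h_0|$ and $|\db h_0|$ are radial. For the second, subtract the eigenvalue equation of $h_0$, and use Cauchy--Schwarz with \eqref{eq.w1}, \eqref{eq.h0} and \eqref{eq.gap}. The third follows from \eqref{eq.w1} and \eqref{eq.gap}. Consequently
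\[
\fq(h_0+h)\ge-C\tau^2+\tfrac c2\|h\|_*^2,\qquad\text{while}\qquad\mu\fb(h_0+h)\ge\tfrac12\mu\fb(h_0)-\mu\fb(h)\ge\tfrac14-\|h\|_*^2 .
\]
For large $\Phi$ this gives $\fq+4C\tau^2\mu\fb\ge0$ on $\C h_0+Y$. By the max-min principle,
\[
\nu_n(\Omega)\ge e^{-\phi_g(0)}(1-4C\tau^2)\,\mu_n(\Lambda).
\]
Here $\phi_g(0)=\sum_{k\ge3}|g_k|^2\le\kappa/3$, and $\tau^2/\kappa\to0$. Moreover $\mu_n(\Lambda)\ge e^{\kappa/2}\mu_n(\Phi)$ by Lemma~\ref{lem.disk}(iii). As $\frac12-\frac13>\frac17$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.2}]
Recall that $\kappa=B\eta(\Omega)/2\pi$, and that the ratio to be estimated is $\nu_n(\Omega)/\mu_n(\Phi)$ in the rescaled variables. For $\Phi\ge\Phi_n$ we use Lemma~\ref{lem.large}. For $\Phi\in[B_0/2\pi,\Phi_n]$, Lemma~\ref{lem.bounded} bounds the ratio from below by $1+c\kappa$. This is at least $e^{c'\kappa}$, because $\kappa\le\Phi_n$. Since $\eta$ vanishes only for disks, the equality case of Theorem~\ref{thm.1} follows too.
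\end{proof}

\begin{remark}\label{rem.sharp}
For fixed $B>2\pi n$, the domains $f_{3,t}(D_1)$, dilated to the prescribed area, have asymmetry at least $c|t|$ and eigenvalue ratio $1+O(t^2)$. So the power $2$ cannot be lowered. For fixed $\Omega$, comparison with an inscribed disk gives $\lambda_n(\Omega,B)\le2B$ for large $B$. By Lemma~\ref{lem.disk}(iii) the ratio is then at most $Ce^{B/2\pi}$. So the exponent cannot grow faster than linearly in $B$.
\end{remark}

\section{Counterexamples}\label{sec.counter}

\begin{proof}[Proof of Theorem~\ref{thm.3}]
(i) The eigenvalues of a disk decrease strictly with the radius, so $\nu_{n+1}(D_n)>\nu_{n+1}(D_{n+1})=1$. Also $\nu_{n-1}(D_n)<1$. Hence $\nu_n(D_n)=1$ is simple, and $\nu_n(D_\Phi)=\mu_n(\Phi)$ for all $\Phi$ near $n$.

Join $n$ disjoint disks of flux $\Phi/n-\eps$ in a chain by thin channels, so as to obtain a simply-connected domain $\Omega_\eps$ of flux $\Phi$. Then $\nu_n(\Omega_\eps)\le\mu_1(\Phi/n-\eps)$. The functions $\mu_n(\Phi)$ and $\mu_1(\Phi/n)$ both equal $1$ at $\Phi=n$. There $K$ is constant, and \eqref{eq.had} gives
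\[
-\frac1{\mu_n'(n)}=n\int_0^1(ye^{1-y})^n\dd y<n\int_0^1ye^{1-y}\dd y=-\frac n{\mu_1'(1)} .
\]
Thus $\mu_1(\Phi/n)<\mu_n(\Phi)$ for $\Phi<n$ close to $n$, and $\nu_n(\Omega_\eps)<\nu_n(D_\Phi)$ for small $\eps$. For $\Phi=n$ we have $\nu_n(\Omega_\eps)\to1=\nu_n(D_n)$, while $\alpha(\Omega_\eps)$ stays bounded away from zero. So Theorem~\ref{thm.2} fails at the threshold.

(ii) Let $\Phi\ge n\ge3$. The annulus $\Omega=\{\eps<|z|^2<\Phi+\eps\}$ has flux $\Phi$. Different angular momenta are orthogonal for both $\|au\|^2$ and $\|u\|^2$. It therefore suffices to find, for each $k\le n$, a function in $H^1_0(\Omega)$ of angular momentum $k-1$ whose quotient is less than $\mu_n(\Phi)$.

For $k<n$ and small $\eps$, such a function exists because $\mu_k(\Phi)<\mu_n(\Phi)$ and a point has zero capacity. For $k=n$, let $u$ be the normalized eigenfunction of $D_{\Phi+\eps}$ associated with $\mu_n(\Phi+\eps)$. Let $\chi$ be a radial cut-off which vanishes for $|z|^2\le\eps$, equals one for $|z|^2\ge2\eps$, and satisfies $|\nabla\chi|\le C\eps^{-1/2}$. Since $|u|\le C|z|^{n-1}$,
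\[
\frac{\|a(\chi u)\|^2}{\|\chi u\|^2}=\mu_n(\Phi+\eps)+\frac{\|u\,\partial_{\bar z}\chi\|^2}{\|\chi u\|^2}\le\mu_n(\Phi)-c\eps+C\eps^{n-1}.
\]
For $n\ge3$ and small $\eps$, this is less than $\mu_n(\Phi)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem.blaschke}}

Let $d=N-n$. The case $d=0$ is trivial, so let $d\ge1$. For a non-zero polynomial $l=l_0+l_1\zeta$, put
\[
b_l=\frac{l_0}{|l_0|}\quad\text{if }|l_0|\ge|l_1|,\qquad b_l=\frac{l_1}{|l_1|}\,\frac{\zeta+l_0/l_1}{1+\overline{(l_0/l_1)}\,\zeta}\quad\text{if }|l_0|\le|l_1| .
\]
The two formulas agree when $|l_0|=|l_1|$. So $b_l$ depends continuously on $l$, for locally uniform convergence in $D_1$. Moreover $b_{tl}=(t/|t|)b_l$ for $t\in\C\setminus\{0\}$.

Every non-zero polynomial $\Pi$ of degree at most $d$ is a product of $d$ such factors, uniquely up to order and scalars. The product $b_\Pi$ of the corresponding $b_l$ is therefore well defined. It is a Blaschke product of degree at most $d$, and $b_{-\Pi}=-b_\Pi$. It is also continuous in $\Pi$: along a sequence converging to a non-zero polynomial, one can normalize all factors but one and extract a subsequence along which all factors converge.

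Send $\Pi$ to the class in $\C^N/Y\cong\R^{2d}$ of the first $N$ Taylor coefficients of $b_\Pi$. This is an odd continuous map on the unit sphere $S^{2d+1}$ of the space of polynomials. By the Borsuk--Ulam theorem it has a zero. \qed

\end{document}
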